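\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{hyp}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pointwise convergence on manifolds]{Pointwise convergence of Schr\"odinger solutions on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Carleson's problem for the Schr\"odinger equation on a complete Riemannian manifold of dimension $d\ge2$. On manifolds with local smoothing, such as hyperbolic space and nontrapping asymptotically Euclidean manifolds, we prove that solutions converge almost everywhere to their initial data in $H^s$ for $s>\frac{d}{2(d+1)}$. The previous bound was $s>\frac12$. Our exponent is the Euclidean one, and it cannot be lowered if the metric is flat on some open set. We also obtain convergence below $H^1$ on every complete manifold, and below $H^{1/2}$ on spheres and Zoll manifolds.

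The main estimate is proved by running the induction on scales of Du and Zhang in frames that move along bicharacteristics. Similar frames appear in the work of Jao on bilinear restriction estimates in the presence of a potential.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the almost everywhere convergence of Schr\"odinger solutions when the Laplacian has variable coefficients. On $\R^d$, Carleson's problem asks for the range of $s$ in which
\begin{equation}\label{e:conv}
\lim_{t\to0}e^{it\Delta}f(x)=f(x)\quad\text{almost everywhere, for all } f\in H^s.
\end{equation}
When $d=1$ the answer is $s\ge\frac14$ \cite{Ca,DK}. In higher dimensions, Sj\"olin \cite{Sj} and Vega \cite{Ve} obtained $s>\frac12$ from local smoothing, and the threshold is now known to be
\[
s_d:=\frac{d}{2(d+1)}.
\]
Bourgain \cite{Bo16} showed that $s\ge s_d$ is necessary. Sufficiency of $s>s_d$ is due to Du, Guth and Li \cite{DGL} for $d=2$ and to Du and Zhang \cite{DZ} in general. The endpoint has been announced in \cite{OA}.

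The same question makes sense for the Laplace--Beltrami operator on any complete manifold, but curved geometries are much less well understood. An abstract argument of Cowling \cite{Co} gives \eqref{e:conv} for $s>1$. Wang and Zhang \cite{WZ} proved that $s>\frac12$ suffices on hyperbolic space and on the sphere. On general compact manifolds they obtained $s>\frac34$ for $d=2$ and $s>\frac9{10}$ for $d=3$, and they pointed out the difficulty of going below $1$ in general. To our knowledge these have remained the best results for arbitrary data. More is known on the sphere for zonal data \cite{CDLY} and for random data \cite{MSSZZ}. On the standard torus the threshold is $\frac d{d+2}$ \cite{CLS,CGZ}, so the exponent $\frac12$ is in fact sharp on $\mathbf T^2$.

It has thus been open whether the Euclidean theorem survives a change of metric, even a small and compactly supported one. We show that it does, and we improve each of the bounds for curved manifolds just quoted from \cite{Co,WZ}.

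\subsection{The setup}

Let $M$ be a smooth complete Riemannian manifold without boundary, of dimension $d\ge2$. Write $P=\sqrt{-\Delta}$, and let $H^s$ be the domain of $P^s$. We say that $f\in L^2(M)$ has \emph{frequency $\lambda$} if $f=1_{[\lambda/2,2\lambda]}(P)f$. Our goal is the maximal estimate
\begin{equation}\label{e:max}
\Bigl\|\sup_{0\le t\le1}|e^{it\Delta}f|\Bigr\|_{L^2(\Omega)}\lesssim_\Omega\|f\|_{H^s}\quad\text{for every compact }\Omega\subset M.
\end{equation}
It suffices to prove this for $f$ with bounded spectrum, in which case the solution is smooth. By density, \eqref{e:max} implies that the solution with data in $H^s$ has a representative that is continuous in $t\in[0,1]$ for almost every $x$. In particular \eqref{e:conv} holds.

The basic result is local, and makes no assumption on the geometry.

\begin{theorem}\label{t:local}
Let $\Omega\subset M$ be compact and let $\Omega'\supset\Omega$ be open. If $f$ has frequency $\lambda\ge1$, then for every $\eps>0$
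\[
\Bigl\|\sup_{0\le t\le1}|e^{it\Delta}f|\Bigr\|_{L^2(\Omega)}\lesssim\lambda^{\frac12+s_d+\eps}\|e^{it\Delta}f\|_{L^2([0,1]\times\Omega')}+\lambda^{-1}\|f\|_{L^2(M)}.
\]
\end{theorem}

Sobolev embedding in time would give the power $\lambda^1$ here. The global geometry enters only through the spacetime norm on the right, so we isolate the following condition.

\begin{hyp}\label{h:ls}
For every precompact open set $\Omega'\subset M$, every $\eps>0$, and every $f$ of frequency $\lambda\ge1$,
\[
\|e^{it\Delta}f\|_{L^2([0,1]\times\Omega')}\lesssim_{\Omega',\eps}\lambda^{-\frac12+\eps}\|f\|_{L^2(M)}.
\]
\end{hyp}

This is the local smoothing estimate, with an epsilon loss allowed. It holds on nontrapping asymptotically Euclidean manifolds and on hyperbolic space \cite{CKS,Doi}. It also holds on certain manifolds with hyperbolic trapping \cite{Da}.

\begin{theorem}\label{t:main}
\leavevmode
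\begin{enumerate}
\item If $M$ satisfies Hypothesis~\ref{h:ls}, then \eqref{e:max} and \eqref{e:conv} hold for all $s>s_d$.
\item If $M$ is flat on some nonempty open set and $0\le s<s_d$, then there exist $f\in H^s$ and $t_k\to0$ such that $\sup_k|e^{it_k\Delta}f|=\infty$ on a set of positive measure.
\end{enumerate}
\end{theorem}

In particular, the threshold is exactly $s_d$ for every nontrapping metric on $\R^d$ that is Euclidean outside a compact set. Without local smoothing we have the following.

\begin{theorem}\label{t:general}
On every complete manifold, \eqref{e:max} and \eqref{e:conv} hold for
\[
s>\min\Bigl\{\frac{3d+1}{2d+6},\ \frac{2d+1}{2d+2}\Bigr\}.
\]
\end{theorem}

The exponent equals $\frac7{10}$ for $d=2$, $\frac56$ for $d=3$, and $1-\frac1{2d+2}$ for $d\ge4$. The torus shows that no exponent below $1-\frac2{d+2}$ works on all manifolds. Hence the gain over Cowling's bound has the correct order as $d\to\infty$.

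Finally, recall that a compact manifold is \emph{Zoll} if all of its geodesics are closed with the same length. The round sphere is the basic example.

\begin{theorem}\label{t:zoll}
There exists $\delta_d>0$ such that \eqref{e:max} and \eqref{e:conv} hold for $s>\frac12-\delta_d$ on every Zoll manifold of dimension $d$.
\end{theorem}

\begin{remark}
We do not treat the endpoint $s=s_d$, and we do not know whether $s_d$ is necessary on hyperbolic space itself. The exponents in Theorems~\ref{t:general} and~\ref{t:zoll} are not claimed to be sharp.
\end{remark}

\subsection{The main ideas}

A solution of frequency $\lambda$ travels a unit distance in time $\lambda^{-1}$. It therefore feels the full curvature on the shortest time scale relevant to the problem, and the coefficients cannot be frozen. On the other hand, the argument of Du and Zhang uses Galilean invariance at each step of an induction on scales.

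Our remedy has a counterpart in Jao's work \cite{Jao} on refined Strichartz estimates for Schr\"odinger operators. As in Koch--Tataru \cite{KT}, passing to a frame that moves along a bicharacteristic changes the equation but preserves a suitable class of equations. Jao showed that this is enough to carry the induction on scales behind Tao's bilinear restriction theorem. We use a similar principle for the maximal problem, implemented on phase functions (Lemma~\ref{l:frame}). In that form it is the parabolic rescaling of H\"ormander operators found in \cite{Lee,GHI,BHS}.

The architecture of the induction, including the choice of exponents, is that of \cite{DZ}. It rests on the broad--narrow decomposition of Bourgain and Guth \cite{BG}. As in the exposition \cite{Hi}, the broad part needs only the multilinear estimate of Bennett, Carbery and Tao \cite{BCT}. We formulate the induction with weights, which removes all pigeonholing and lets the ratio $K$ between consecutive scales be a constant.

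Oscillatory integrals with curved rays often obey worse estimates than their Euclidean counterparts \cite{Bo91}. No such loss occurs here. The multilinear estimate holds for curved rays, and the rescaling step uses only that a bent tube of eccentricity $K$ is covered by $O(K)$ balls. For a related transfer of decoupling methods to manifolds, see \cite{ILX}.

The low-dimensional part of Theorem~\ref{t:general} uses a variable-coefficient bilinear restriction estimate instead, following Tao and Vargas \cite{TV}. On a Zoll manifold there is no local smoothing, but the spectrum is close to the set of squares. There we localize to balls only slightly larger than a wavelength, and use the circle method to separate the arithmetic of the maximizing time from a Euclidean maximal estimate.

\section{Preliminaries}

\subsection{Notation}

We write $z=(t,x)\in\R^{1+d}$, $\jb{x}=(1+|x|^2)^{1/2}$ and $Q=[-\frac12,\frac12)^d$. For a cube $\sigma$ we set $g_\sigma=1_\sigma g$, and $2\sigma$ denotes the concentric dilate. The letter $A$ stands for an exponent that may be taken as large as we please.

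For $\ell\in\Z^d$ put $g^\ell(\zeta)=e^{i\ell\cdot\zeta}g(\zeta)$. Suppose that $g$ is supported in $Q$ and that the derivatives of $k$ up to order $A$ are bounded by $C$ on $2Q$. Expanding a cutoff multiple of $k$ in a Fourier series gives, for any real $\psi$,
\begin{equation}\label{e:fs}
\Bigl|\int e^{i\psi}kg\,d\zeta\Bigr|\lesssim C\sum_{\ell\in\Z^d}\jb{\ell}^{-A}\Bigl|\int e^{i\psi}g^\ell\,d\zeta\Bigr|.
\end{equation}

\subsection{Oscillatory integrals}

Let $E\in C_c^\infty(\R^{1+d}\times\R^d)$ be real, with $E(z,0)=0$ and $\partial_\eta E(z,0)=0$. Assume that $\|E\|_{C^6}$ is smaller than a suitable dimensional constant. For $N\ge1$ define
\begin{equation}\label{e:T}
\Phi(z,\eta)=x\cdot\eta+\tfrac12t|\eta|^2+NE(z/N,\eta),\qquad Tf(z)=\int_Qe^{i\Phi(z,\eta)}f(\eta)\,d\eta.
\end{equation}

\begin{proposition}\label{p:osc}
For $\eps>0$ and $\frac{2(d+3)}{d+1}<r<\frac{2(d+2)}d$, we have, uniformly in $N$,
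\begin{align}
\Bigl\|\sup_{|t|\le N}|Tf|\Bigr\|_{L^2(\R^d)}&\lesssim N^{s_d+\eps}\|f\|_2,\label{e:osc2}\\
\Bigl\|\sup_{|t|\le N}|Tf|\Bigr\|_{L^r(|x|\le N)}&\lesssim\|f\|_2.\label{e:oscr}
\end{align}
\end{proposition}

These estimates are proved in Sections~\ref{s:weighted} and~\ref{s:bilinear}. To transfer them to $M$ we use finite speed of propagation.

\begin{lemma}\label{l:locality}
Let $\beta\in C_c^\infty((0,\infty))$ and $a>0$. For $\lambda\ge1$ and $|t|\le a/\lambda$ we can write
\[
e^{it\Delta}\beta(P/\lambda)=W+W',
\]
where $Wf(x)$ depends only on the restrictions of $f$ and of the metric to the ball of radius $C_\beta a$ about $x$, and $\|W'\|_{L^2(M)\to L^\infty(\Omega)}\lesssim\lambda^{-A}$ for every compact $\Omega$.
\end{lemma}

\begin{proof}
Let $\mu(\rho)=e^{-it\rho^2}\beta(|\rho|/\lambda)$, so that $\mu(P)=\frac1{2\pi}\int\hat\mu(s)\cos(sP)\,ds$. If $C_\beta$ is large, integration by parts shows that $\hat\mu$ and its derivatives are $O((\lambda|s|)^{-A})$ for $|s|\ge C_\beta a/2$. Define $W$ by inserting an even cutoff which equals $1$ for $|s|\le C_\beta a/2$ and is supported in $|s|<C_\beta a$. The first claim is finite speed of propagation for $\cos(sP)$. The remainder is a spectral multiplier of size $O(\lambda^{-A}\jb{\rho}^{-A})$, so the second claim follows from local elliptic regularity.
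\end{proof}

\begin{lemma}\label{l:short}
Let $\Omega,\Omega'$ be as in Theorem~\ref{t:local}, and let $r$ be as in Proposition~\ref{p:osc}. There exists $a>0$ such that, for $f$ of frequency $\lambda\ge1$,
\begin{align}
\Bigl\|\sup_{|t|\le a/\lambda}|e^{it\Delta}f|\Bigr\|_{L^2(\Omega)}&\lesssim\lambda^{s_d+\eps}\|f\|_{L^2(\Omega')}+\lambda^{-A}\|f\|_{L^2(M)},\label{e:short2}\\
\Bigl\|\sup_{|t|\le a/\lambda}|e^{it\Delta}f|\Bigr\|_{L^r(\Omega)}&\lesssim\lambda^{d(\frac12-\frac1r)}\|f\|_{L^2(M)}.\label{e:shortr}
\end{align}
\end{lemma}

\begin{proof}
We may take $\lambda$ large. By compactness it suffices to work near one point of $\Omega$, which we take as the origin of normal coordinates. Let $\chi$ be a cutoff that equals $1$ near the origin and has small support in $\Omega'$. Choose $\beta\in C_c^\infty((\frac14,4))$ equal to $1$ on $[\frac12,2]$, so that $f=\beta(P/\lambda)f$. By Lemma~\ref{l:locality} with $a$ small, we may replace $f$ by $\chi f$, and $M$ by a compact manifold containing an isometric copy of the coordinate patch. The errors are $O(\lambda^{-A}\|f\|_2)$.

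Put $h=(16\lambda)^{-1}$. The WKB parametrix \cite[Section 2]{BGT} gives, for small $|z|$,
\[
e^{-ith\Delta/2}\beta(P/\lambda)(\chi f)(x)=h^{-\frac d2}\int e^{i\varphi(z,\eta)/h}b(z,\eta;h)G(\eta)\,d\eta+O(h^A\|f\|_2).
\]
Here $\|G\|_2\lesssim\|\chi f\|_2$, and $b$ is bounded in $C^\infty$ and supported in $\eta\in Q$. The phase solves $\partial_t\varphi=\frac12|\partial_x\varphi|^2$, with the norm given by the metric, and $\varphi(0,x,\eta)=x\cdot\eta$.

The function $E_0=\varphi-x\cdot\eta-\frac12t|\eta|^2$ vanishes to second order both at $z=0$ and at $\eta=0$. Let $E(z,\eta)$ be $\delta^{-1}E_0(\delta z,\eta)$ times a fixed cutoff equal to $1$ for $|z|\le2$ and $\eta\in Q$. Then $\|E\|_{C^6}=O(\delta)$, so $E$ is admissible in \eqref{e:T} once $\delta$ is fixed small. With $N=\delta/h$ we have $\varphi(z,\eta)/h=\Phi(z/h,\eta)$ for $|z|\le2\delta$. By \eqref{e:fs}, the main term above is bounded by
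\[
Ch^{-\frac d2}\sum_\ell\jb{\ell}^{-A}|TG^\ell(z/h)|.
\]
Both estimates now follow from Proposition~\ref{p:osc}.
\end{proof}

\subsection{Moving frames}

Let $\tau\subset Q$ be a cube of side $\theta$ and center $\eta_\tau$, and suppose that $R:=N\theta^2\ge1$. The rays with initial frequency $\eta_\tau$ are the level curves of $\partial_\eta\Phi(\cdot,\eta_\tau)$. The map
\[
\Lambda_\tau(z)=\bigl(\theta^2t,\ \theta\,\partial_\eta\Phi(z,\eta_\tau)\bigr)
\]
straightens these rays and rescales. When $E=0$ it is a Galilei boost followed by a parabolic dilation.

\begin{lemma}\label{l:frame}
The map $\Lambda_\tau$ is a diffeomorphism of $\R^{1+d}$, and for $\zeta\in2Q$
\begin{equation}\label{e:frame}
\Phi(z,\eta_\tau+\theta\zeta)=\Phi(z,\eta_\tau)+\Psi_\tau(\Lambda_\tau z,\zeta),\qquad
\Psi_\tau(z,\zeta)=x\cdot\zeta+\tfrac12t|\zeta|^2+RF_\tau(z/R,\zeta).
\end{equation}
Here $F_\tau$ is supported in $\zeta\in3Q$ and satisfies $\|F_\tau\|_{C^4}\lesssim_d\|E\|_{C^6}$. Each $C^k$ norm of $F_\tau$ is bounded independently of $\tau$ and $N$. For $\tau=Q$, the map $\Lambda_\tau$ is the identity and $\Psi_\tau=\Phi$ for $\zeta\in2Q$.
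\end{lemma}

\begin{proof}
The map $\Gamma(z)=(t,x+t\eta_\tau+\partial_\eta E(z,\eta_\tau))$ is a $C^5$-small, compactly supported perturbation of a shear. It is therefore a diffeomorphism, and the derivatives of its inverse are bounded uniformly in $\tau$. If $(\tilde t,\tilde x)=\Lambda_\tau z$, then $\Gamma(z/N)=(\tilde t/R,\theta\tilde x/R)$. Taylor's formula in $\eta$ gives \eqref{e:frame} with
\[
F_\tau(z,\zeta)=\chi(\zeta)\int_0^1(1-s)\bigl\langle\partial_\eta^2E\bigl(\Gamma^{-1}(t,\theta x),\eta_\tau+s\theta\zeta\bigr)\zeta,\zeta\bigr\rangle\,ds,
\]
where $\chi\in C_c^\infty(3Q)$ equals $1$ on $2Q$. The bounds follow because $\theta\le1$. The last assertion holds because $E$ vanishes to second order at $\eta=0$.
\end{proof}

We write $T_\tau g(z)=\int e^{i\Psi_\tau(z,\zeta)}g(\zeta)\,d\zeta$. Each $\Psi_\tau$ is obtained directly from $\Phi$, so the bounds in the lemma do not deteriorate as the induction proceeds.

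\section{Proofs of Theorems~\ref{t:local}--\ref{t:general}}

In this section we assume Proposition~\ref{p:osc}. Write $u=e^{it\Delta}f$.

\begin{proof}[Proof of Theorem~\ref{t:local}]
We may assume $a\le1$ in Lemma~\ref{l:short}. Then for each $x$,
\[
\sup_{0\le t\le1}|u(t,x)|^2\le\frac\lambda a\int_0^1\sup_{|t-t'|\le a/\lambda}|u(t,x)|^2\,dt'.
\]
Integrate over $\Omega$ and apply \eqref{e:short2} to the data $u(t')$.
\end{proof}

This step is a version of the time localization of Lee \cite{Lee2}.

\begin{proof}[Proof of Theorem~\ref{t:main}(1) and Theorem~\ref{t:general}]
The part of $f$ with spectrum in $[0,1]$ is controlled by local elliptic regularity. By summation over dyadic frequencies, it then suffices to bound the left side of \eqref{e:max} by the appropriate power of $\lambda$ when $f$ has frequency $\lambda$ and $\|f\|_2=1$.

Theorem~\ref{t:local} gives the bound $\lambda^{s_d+2\eps}$ under Hypothesis~\ref{h:ls}. By conservation of mass, it gives $\lambda^{\frac12+s_d+\eps}$ in general, and $\frac12+s_d=\frac{2d+1}{2d+2}$. Alternatively, sum the $r$th power of \eqref{e:shortr} over $O(\lambda)$ time intervals and use H\"older's inequality on $\Omega$. This gives the exponent $d(\frac12-\frac1r)+\frac1r$, which tends to $\frac{3d+1}{2d+6}$ as $r\downarrow\frac{2(d+3)}{d+1}$.
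\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
Bourgain \cite{Bo16} (see also \cite{Pi}) constructs $\lambda_j\to\infty$ and $F_j\in L^2(\R^d)$, with $\|F_j\|_2=1$ and Fourier support in $|\xi|\sim\lambda_j$, such that
\begin{equation}\label{e:bourgain}
\lambda_j^{-s}\Bigl\|\sup_{0<t\le a/\lambda_j}|e^{it\Delta_{\R^d}}F_j|\Bigr\|_{L^1(|x|\le1)}\to\infty.
\end{equation}
Here $a$ is a constant; the times used in his construction are $O(\lambda_j^{-1})$. Since $|\partial_te^{it\Delta_{\R^d}}F_j|\lesssim\lambda_j^{2+d/2}$, we may restrict the supremum to a finite set $\mathcal T_j\subset(0,a/\lambda_j]$. Call the resulting maximal function $m_j$, and enumerate $\bigcup_j\mathcal T_j$ as a sequence $t_k\to0$.

Choose $\beta\in C_c^\infty((0,\infty))$ with $\beta(|D|/\lambda_j)F_j=F_j$ for all $j$. After multiplying the metric by a constant, we may assume that $M$ contains a Euclidean ball $D$, centered at $0$, of radius $2+C_\beta a$. For $|y|\le2$ let
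\[
f_{j,y}=\beta(P/\lambda_j)\bigl(1_DF_j(\cdot-y)\bigr),\qquad\text{so that}\quad\|f_{j,y}\|_{H^s}\lesssim\lambda_j^s.
\]
Lemma~\ref{l:locality}, applied on $M$ and on $\R^d$, gives
\[
\max_{t\in\mathcal T_j}|e^{it\Delta}f_{j,y}(x)|=m_j(x-y)+O(\lambda_j^{-1})\quad\text{for }|x|\le1.
\]

Suppose that $\sup_k|e^{it_k\Delta}f|<\infty$ almost everywhere for every $f\in H^s$. By Nikishin's theorem \cite[Chapter VI]{GR}, there is a subset $Y$ of the unit ball, of positive measure, such that this maximal operator maps $H^s$ boundedly into $L^{2,\infty}(Y)$. Hence, for large $j$,
\[
|\{x\in Y:m_j(x-y)>\alpha\}|\lesssim\lambda_j^{2s}\alpha^{-2}\quad\text{for }\alpha\ge1,\ |y|\le2.
\]
Integrating in $y$ gives $|Y|\,|\{|x|\le1:m_j(x)>\alpha\}|\lesssim\lambda_j^{2s}\alpha^{-2}$. Therefore $\|m_j\|_{L^1(|x|\le1)}\lesssim\lambda_j^s$, which contradicts \eqref{e:bourgain}.
\end{proof}

\section{A weighted $L^2$ estimate}\label{s:weighted}

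This section proves \eqref{e:osc2}. Fix $\eps>0$ and a large integer $K$, to be chosen in terms of $\eps$ and $E$. Implicit constants may depend on $\eps$ and $E$, but they depend on $K$ only where this is indicated.

\subsection{The inductive quantity}

Tile $\R^{1+d}$ by lattice cubes $B$ of side $K^2$, with centers $z_B$. Put
\[
p=\frac{2(d+1)}{d-1},\qquad m=\frac{d+1}2,\qquad\text{so that}\quad\frac2p+\frac1m=1.
\]
A \emph{weight} is a family $w=(w_B)$ of nonnegative numbers. Define
\[
[w]=\sup_D\Bigl(r^{-d}\sum_{B\cap D\ne\emptyset}w_B^m\Bigr)^{1/m},
\]
where $D$ ranges over all balls and $r\ge K^2$ is the radius of $D$. We say that $w$ has \emph{duration} $R$ if the time coordinates of the centers $z_B$ with $w_B\ne0$ lie in an interval of length $R$. Both notions are invariant under lattice translations of $w$.

For $j\ge0$ with $R_j:=NK^{-2j}\ge1$, let $\mathcal A_j$ be the least constant such that
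\begin{equation}\label{e:Aj}
\sum_Bw_B\|T_\tau g\|_{L^p(B)}^2\le\mathcal A_j[w]\,\|g\|_2^2
\end{equation}
for all cubes $\tau$ in the partition of $Q$ into cubes of side $K^{-j}$, all $g\in L^2(Q)$, and all weights of duration $R_j$.

\begin{proposition}\label{p:A}
If $K$ is sufficiently large, then $\mathcal A_0\lesssim_KN^{2s_d+\eps}$.
\end{proposition}

For $z,z'\in B$, all $\zeta$-derivatives of $\Psi_\tau(z,\zeta)-\Psi_\tau(z',\zeta)$ are $O(K^2)$ on $2Q$. Hence \eqref{e:fs} yields
\begin{equation}\label{e:const}
|T_\tau g(z)|\lesssim_K\sum_\ell\jb{\ell}^{-A}|T_\tau g^\ell(z')|\qquad\text{for }z,z'\in B.
\end{equation}

\begin{proof}[Proof of \eqref{e:osc2}]
Above each spatial lattice cube of side $K^2$, select a cube $B$ that meets $\{|t|\le N\}$ and maximizes $\|Tf\|_{L^\infty(B)}$. Let $w$ be the indicator of the selected cubes. Then $[w]\lesssim1$, and $w$ is a sum of $O_K(1)$ weights of duration $N$. Since $T=T_Q$, the bound \eqref{e:const} gives
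\[
\int\sup_{|t|\le N}|Tf|^2\,dx\lesssim_K\sum_\ell\jb{\ell}^{-A}\sum_Bw_B\|Tf^\ell\|_{L^p(B)}^2\lesssim_K\mathcal A_0\|f\|_2^2.
\]
Now apply Proposition~\ref{p:A}.
\end{proof}

In the next two subsections we fix $\tau$ of side $K^{-j}$ with $R=R_j\ge K^6$, and write $\Psi=\Psi_\tau$. Partition $Q$ into cubes $\sigma$ of side $K^{-1}$, with centers $\zeta_\sigma$.

For each $z$, the map $\zeta\mapsto\xi=\partial_x\Psi(z,\zeta)$ is a diffeomorphism of $\R^d$ close to the identity. Thus
\[
\partial_t\Psi(z,\zeta)=h_z(\partial_x\Psi(z,\zeta)),
\]
where $h_z(\xi)-\frac12|\xi|^2$ is small in $C^3$. Put $v(z,\zeta)=(\nabla h_z)(\partial_x\Psi(z,\zeta))$. The vector $(1,-v)$ is normal to the hypersurface $\zeta\mapsto\nabla_z\Psi(z,\zeta)$, and
\begin{equation}\label{e:v}
|\nabla_\zeta v|\lesssim_d1,\qquad|\nabla_zv|\lesssim_dR^{-1}.
\end{equation}
Let $C_0$ be a large dimensional constant. We call a family of cubes $\sigma$ \emph{narrow at $B$} if the points $v(z_B,\zeta_\sigma)$ lie within $C_0/K$ of an affine hyperplane in $\R^d$. We call $(\sigma_0,\dots,\sigma_d)$ \emph{transverse at $B$} if each of the points $v(z_B,\zeta_{\sigma_i})$ is at distance greater than $C_0/K$ from the affine span of the others.

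\subsection{The narrow case}

We use the decoupling theorem of Bourgain and Demeter \cite{BD} in the following form. Let $\tilde h$ be a function on $\R^{d-1}$ with bounded third derivatives and with Hessian close to the identity. Suppose that the functions $F_\sigma$ on $\R^d$ have Fourier supports within $O(K^{-2})$ of the graph of $\tilde h$, above boundedly overlapping balls of radius $O(K^{-1})$ in a bounded region. Then
\begin{equation}\label{e:BD}
\Bigl\|\sum_\sigma F_\sigma\Bigr\|_{L^p(\R^d)}^2\lesssim K^\eps\sum_\sigma\|F_\sigma\|_{L^p(\R^d)}^2.
\end{equation}
The next lemma combines the slicing argument of \cite[Section 9]{Gu} with the approximation argument of \cite{BHS}.

\begin{lemma}\label{l:narrow}
If $\mathcal S$ is narrow at $B$, then
\[
\Bigl\|\sum_{\sigma\in\mathcal S}T_\tau g_\sigma\Bigr\|_{L^p(B)}^2\lesssim K^\eps\,\mathcal N_B(g),
\]
where
\[
\mathcal N_B(g):=\sum_{\ell\in\Z^d}\sum_{k\in\Z^{1+d}}\jb{\ell}^{-A}\jb{k}^{-A}\sum_\sigma\|T_\tau g_\sigma^\ell\|_{L^p(B+K^2k)}^2
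\]
and the last sum runs over all cubes $\sigma$.
\end{lemma}

\begin{proof}
Define the frozen operator
\[
\mathcal Eg(y)=\int e^{i[\Psi(z_B,\zeta)+y\cdot\nabla_z\Psi(z_B,\zeta)]}g(\zeta)\,d\zeta.
\]
Its phase differs from $\Psi(z_B+y,\zeta)$ by a function whose $\zeta$-derivatives are $O(|y|^2/R)$. Since $R\ge K^4$, the bound \eqref{e:fs} gives, for all $y\in\R^{1+d}$,
\begin{equation}\label{e:compare}
\begin{split}
|T_\tau g(z_B+y)|&\lesssim\jb{y/K^2}^{2A}\sum_\ell\jb{\ell}^{-A}|\mathcal Eg^\ell(y)|,\\
|\mathcal Eg(y)|&\lesssim\jb{y/K^2}^{2A}\sum_\ell\jb{\ell}^{-A}|T_\tau g^\ell(z_B+y)|.
\end{split}
\end{equation}
Let $\psi$ be a Schwartz function with compact Fourier support and with $|\psi|\ge1$ on the unit cube centered at $0$. Put $F_\sigma(y)=\psi(y/K^2)\mathcal Eg_\sigma(y)$. We claim that, for every $g$,
\begin{equation}\label{e:slice}
\Bigl\|\sum_{\sigma\in\mathcal S}F_\sigma\Bigr\|_{L^p(\R^{1+d})}^2\lesssim K^\eps\sum_{\sigma\in\mathcal S}\|F_\sigma\|_{L^p(\R^{1+d})}^2.
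\end{equation}
The lemma follows by applying the first line of \eqref{e:compare}, then \eqref{e:slice} to each $g^\ell$, and then the second line of \eqref{e:compare}. The rapid decay of $\psi$ absorbs the polynomial factor.

To prove the claim, write $h=h_{z_B}$. After a rotation of the spatial variables, the hyperplane is $\{v_d=c\}$ with $c=O(1)$. Define
\[
\tilde h(\xi')=\min_{\xi_d}\bigl(h(\xi',\xi_d)-c\xi_d\bigr).
\]
The Hessian of $\tilde h$ is a Schur complement of the Hessian of $h$, so it is close to the identity. The third derivatives of $\tilde h$ are bounded.

If $\xi=\partial_x\Psi(z_B,\zeta)$ with $\zeta\in\sigma\in\mathcal S$, then $|\partial_dh(\xi)-c|\lesssim K^{-1}$. Thus $\xi_d$ is within $O(K^{-1})$ of the minimizer, and
\[
h(\xi)-c\xi_d=\tilde h(\xi')+O(K^{-2}).
\]
The minimizer is a Lipschitz function of $\xi'$. So the projections of the sets $\partial_x\Psi(z_B,\sigma)$, $\sigma\in\mathcal S$, to the $\xi'$ variables lie in boundedly overlapping balls of radius $O(K^{-1})$.

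Write $y=(t,x',x_d)$. On the slice $x_d=b-ct$ we have
\[
th(\xi)+x\cdot\xi=t(h(\xi)-c\xi_d)+x'\cdot\xi'+b\xi_d.
\]
Hence the restrictions of the $F_\sigma$ to each slice satisfy the hypotheses of \eqref{e:BD}. Integrating in $b$ and using Minkowski's inequality proves \eqref{e:slice}.
\end{proof}

\subsection{The broad case}

Let $q=\frac{2(d+1)}d$. We recall the variable-coefficient multilinear theorem \cite[Theorem 6.2]{BCT}. For $0\le i\le d$ let
\[
S_ig(y)=\int e^{i\rho\phi_i(y/\rho,\zeta)}a_i(y/\rho,\zeta)g(\zeta)\,d\zeta,\qquad y\in\R^{1+d},
\]
with smooth real phases and smooth compactly supported amplitudes. Suppose that the vectors $\bigwedge_k\partial_{\zeta_k}\nabla_y\phi_i$, $0\le i\le d$, have determinant at least $\nu$ in absolute value on the supports of the amplitudes. Then for $\rho\ge1$,
\begin{equation}\label{e:BCT}
\Bigl\|\prod_i|S_ig_i|^{\frac1{d+1}}\Bigr\|_{L^q}^2\lesssim\rho^\eps\prod_i\|g_i\|_2^{\frac2{d+1}}.
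\end{equation}
The constant depends on $\eps$, $\nu$, the amplitudes, and upper bounds for the derivatives of the phases.

Let $\mathcal M_B(g)$ be the maximum of $\prod_i\|T_\tau g_{\sigma_i}\|_{L^p(B)}^{2/(d+1)}$ over the tuples that are transverse at $B$. If there are none, set $\mathcal M_B(g)=0$.

\begin{lemma}\label{l:broad}
If $w$ has duration $R$, then $\sum_Bw_B\mathcal M_B(g)\lesssim_KR^{2s_d+\eps}[w]\,\|g\|_2^2$.
\end{lemma}

\begin{proof}
There are $O_K(1)$ tuples, so we may fix one and discard the cubes $B$ at which it is not transverse. Group the remaining cubes into disjoint lattice cubes $\Box$ of side $\rho\sim R/K^2$, with centers $(t_\Box,x_\Box)$. These lie in a strip $|t-t_0|\lesssim R$. We first show that, for any functions $g_i$ supported in $\sigma_i$,
\begin{equation}\label{e:boxes}
\sum_\Box\Bigl\|\prod_i|T_\tau g_i|^{\frac1{d+1}}\Bigr\|_{L^q(\Box)}^2\lesssim_KR^\eps\sum_i\|g_i\|_2^2.
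\end{equation}

Suppose the tuple is transverse at $B\subset\Box$. The reciprocal of the inradius of a simplex is the sum of the reciprocals of its heights. So the simplex with vertices $v(z_B,\zeta_{\sigma_i})$ contains a ball of radius $C_0/((d+1)K)$. By \eqref{e:v}, replacing these vertices by $v(z,\zeta_i)$, with $z\in2\Box$ and $\zeta_i\in2\sigma_i$, moves them by $O_d(K^{-1})$. If $C_0$ is large, the new simplex therefore has volume $\gtrsim K^{-d}$. Consequently \eqref{e:BCT} applies on $\Box$, with $\nu\sim K^{-d}$, to the phase
\[
\phi(y,\zeta)=\rho^{-1}\bigl[\Psi((t_\Box,x_\Box)+\rho y,\zeta)-\Psi((t_\Box,x_\Box),\zeta)\bigr].
\]
The derivatives of this phase are bounded uniformly for bounded $y$.

To sum over $\Box$, choose $\chi_i\in C_c^\infty(2\sigma_i)$ equal to $1$ on $\sigma_i$, and write
\[
g_i(\zeta)=\chi_i(\zeta)e^{-it_0|\zeta|^2/2}\int e^{-iy\cdot\zeta}G_i(y)\,dy,\qquad\|G_i\|_2\sim\|g_i\|_2.
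\]
The kernel of the map $G_i\mapsto T_\tau g_i$ is
\[
\int e^{i[(x-y)\cdot\zeta+\frac12(t-t_0)|\zeta|^2+RF_\tau(z/R,\zeta)]}\chi_i(\zeta)\,d\zeta.
\]
For $z$ in the strip and $|x-y|\ge CR$, integration by parts shows that it is $O_K(|x-y|^{-A})$. Set
\[
e_{i,\Box}^2=\int\jb{(y-x_\Box)/R}^{-d-1}|G_i(y)|^2\,dy,\qquad\text{so that}\quad\sum_\Box e_{i,\Box}^2\lesssim_K\|g_i\|_2^2.
\]
On $\Box$, the part of $G_i$ supported in $|y-x_\Box|\ge2CR$ contributes $O_K(R^{-A}e_{i,\Box})$ to $T_\tau g_i$. The remaining part has $L^2$ norm $O(e_{i,\Box})$, so its contribution is also $O(e_{i,\Box})$ pointwise. Applying \eqref{e:BCT} to the remaining parts, we bound the term of \eqref{e:boxes} indexed by $\Box$ by
\[
C_KR^\eps\prod_ie_{i,\Box}^{2/(d+1)}\le C_KR^\eps\sum_ie_{i,\Box}^2.
\]
This proves \eqref{e:boxes}.

Next apply \eqref{e:const} to each factor, with a common point $z'$, and average over $z'\in B$. Since $\frac2{d+1}\le1$, we obtain
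\[
\prod_i\|T_\tau g_{\sigma_i}\|_{L^p(B)}^{\frac2{d+1}}\lesssim_K\sum_{\ell_0,\dots,\ell_d}\Bigl(\prod_i\jb{\ell_i}^{-A}\Bigr)\Bigl\|\prod_i|T_\tau g_{\sigma_i}^{\ell_i}|^{\frac1{d+1}}\Bigr\|_{L^q(B)}^2.
\]
Multiply by $w_B$, and sum over $B\subset\Box$ using H\"older's inequality with $\frac2q+\frac1{d+1}=1$. Because $d+1=2m$, the weight contributes
\[
\Bigl(\sum_{B\subset\Box}w_B^{d+1}\Bigr)^{\frac1{d+1}}\le\Bigl(\sup_Bw_B^m\sum_{B\subset\Box}w_B^m\Bigr)^{\frac1{d+1}}\lesssim_K[w]R^{\frac d{d+1}}.
\]
The lemma now follows from \eqref{e:boxes}.
\end{proof}

\subsection{Induction on scales}

The narrow terms are estimated by passing to the frame attached to $\sigma$.

\begin{lemma}\label{l:rescale}
If $R=R_j\ge K^6$ and $w$ has duration $R$, then
\[
\sum_Bw_B\|T_\tau g_\sigma\|_{L^p(B)}^2\lesssim K^{\frac{2d}{d+1}}\mathcal A_{j+1}[w]\,\|g_\sigma\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $\tau'=\eta_\tau+K^{-j}\sigma$ and $g'(\zeta)=K^{-d/2}g_\sigma(\zeta_\sigma+\zeta/K)$, so that $\|g'\|_2=\|g_\sigma\|_2$. Applying \eqref{e:frame} to $\tau$ and to $\tau'$ gives
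\[
|T_\tau g_\sigma(z)|=K^{-\frac d2}|T_{\tau'}g'(\Theta z)|,\qquad\Theta(z)=\Lambda_{\tau'}\Lambda_\tau^{-1}(z)=\bigl(K^{-2}t,\ K^{-1}\partial_\zeta\Psi_\tau(z,\zeta_\sigma)\bigr).
\]
The map $z\mapsto(t,\partial_\zeta\Psi_\tau(z,\zeta_\sigma))$ is bi-Lipschitz with dimensional constants. Hence $\Theta$ has the following properties.
\begin{itemize}
\item Its Jacobian is comparable to $K^{-d-2}$.
\item The image of a cube $B$ has diameter $O(K)$, and so meets $O(1)$ lattice cubes $B'$.
\item The preimage of a ball of radius $r$ is covered by $O(K)$ balls of radius $O(Kr)$.
\end{itemize}
Define a new weight by
\[
w'_{B'}=\Bigl(\sum_{\Theta(B)\cap B'\ne\emptyset}w_B^m\Bigr)^{1/m}.
\]
By the last two properties, the sum of $(w'_{B'})^m$ over the cubes meeting a ball of radius $r\ge K^2$ is $O(K(Kr)^d[w]^m)$. Therefore
\[
[w']\lesssim K^{\frac{d+1}m}[w]=K^2[w].
\]
Moreover, $w'$ has duration $R/K^2+O(K^2)\le2R_{j+1}$, so it is a sum of two weights of duration $R_{j+1}$.

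Using $\frac2p\le1$, then H\"older's inequality in $B$, and then a change of variables, we obtain
\begin{align*}
\sum_Bw_B\|T_\tau g_\sigma\|_{L^p(B)}^2&\le\sum_{B'}\sum_Bw_B\|T_\tau g_\sigma\|_{L^p(B\cap\Theta^{-1}B')}^2
\le\sum_{B'}w'_{B'}\|T_\tau g_\sigma\|_{L^p(\Theta^{-1}B')}^2\\
&\lesssim K^{-d+\frac{2(d+2)}p}\sum_{B'}w'_{B'}\|T_{\tau'}g'\|_{L^p(B')}^2.
\end{align*}
The exponent of $K$ equals $-\frac2{d+1}$. Now apply \eqref{e:Aj} with $j+1$ in place of $j$, and note that $2-\frac2{d+1}=\frac{2d}{d+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:A}]
Suppose first that $1\le R_j<K^6$. The weight in \eqref{e:Aj} then lives in a strip $|t-t_0|\lesssim_K1$. Let $G(x)=\int e^{i(x\cdot\zeta+t_0|\zeta|^2/2)}g\,d\zeta$. In the strip, \eqref{e:fs} gives
\[
|T_\tau g(z)|\lesssim_K\sum_\ell\jb{\ell}^{-A}|G(x+\ell)|.
\]
Since $G$ has Fourier support in $Q$, the suprema of $|G|$ over unit cubes have $\ell^2$ norm $O(\|g\|_2)$. Also $w_B\lesssim_K[w]$. Hence $\mathcal A_j\lesssim_K1$.

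Now suppose that $R_j\ge K^6$. Fix $B$ and put $a_\sigma=\|T_\tau g_\sigma\|_{L^p(B)}$. Let $\mathcal S$ be the set of cubes with $a_\sigma\ge K^{-d}\max_{\sigma'}a_{\sigma'}$. The other cubes contribute at most $\max_\sigma a_\sigma\le\mathcal N_B(g)^{1/2}$ to $\|T_\tau g\|_{L^p(B)}$.

If $\mathcal S$ is narrow at $B$, Lemma~\ref{l:narrow} applies. Otherwise, choose a simplex of maximal volume with vertices among the points $v(z_B,\zeta_\sigma)$, $\sigma\in\mathcal S$. By maximality, none of these points is farther from the hyperplane of a face than the opposite vertex is. Each height therefore exceeds $C_0/K$, and the corresponding tuple is transverse at $B$. In this case
\[
\|T_\tau g\|_{L^p(B)}^2\le K^{2d}\max_\sigma a_\sigma^2\le K^{4d}\mathcal M_B(g).
\]
In both cases,
\[
\|T_\tau g\|_{L^p(B)}^2\lesssim K^\eps\mathcal N_B(g)+K^{4d}\mathcal M_B(g).
\]

Multiply by $w_B$ and sum. We treat the second term by Lemma~\ref{l:broad}. For the first, we apply Lemma~\ref{l:rescale} to each $g_\sigma^\ell$ and each lattice translate of $w$, and use $\sum_\sigma\|g_\sigma\|_2^2=\|g\|_2^2$. The result is
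\[
\mathcal A_j\le CK^{4s_d+\eps}\mathcal A_{j+1}+C_KR_j^{2s_d+\eps},
\]
with $C$ independent of $K$. The numbers $b_j=R_j^{-2s_d-\eps}\mathcal A_j$ thus satisfy
\[
b_j\le CK^{-\eps}b_{j+1}+C_K.
\]
Choose $K$ so that $CK^{-\eps}\le\frac12$, and iterate up to the first $j$ with $R_j<K^6$. This gives $b_0\lesssim_K1$.
\end{proof}

\section{The bilinear estimate}\label{s:bilinear}

Here we prove \eqref{e:oscr}. We may assume that $N$ is large and, by the triangle inequality, that $f$ is supported in a cube of small fixed side. For dyadic cubes $\tau,\tau'$ of equal side, write $\tau\sim\tau'$ if they are not adjacent but their parents are.

Since $E$ is small, the phase in \eqref{e:T} satisfies the Carleson--Sj\"olin condition with principal curvatures of one sign. We may therefore use the theorem of Blair and Sogge \cite[Theorem 2.1]{BS}, which is an epsilon-free form of the bilinear estimate of Lee \cite{Lee}. Applied to $f_\tau+f_{\tau'}$ and rescaled, it states that if $\tau\sim\tau'$ have side $\theta\ge CN^{-1/2}$, then
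\begin{equation}\label{e:BS}
\|Tf_\tau\,Tf_{\tau'}\|_{L^{r/2}(|z|\le3N)}\lesssim\theta^{d-\frac{2(d+2)}r}\bigl(\|f_\tau\|_2^2+\|f_{\tau'}\|_2^2\bigr).
\end{equation}

If $|t-t'|\le\theta^{-1}$, the $\zeta$-derivatives of $\Phi(t,x,\eta_\tau+\theta\zeta)-\Phi(t',x,\eta_\tau+\theta\zeta)$ of positive order are $O(1)$. So \eqref{e:fs} gives
\begin{equation}\label{e:timeconst}
|Tf_\tau(t,x)|\lesssim\sum_\ell\jb{\ell}^{-A}\bigl|T(e^{i\ell\cdot\eta/\theta}f_\tau)(t',x)\bigr|.
\end{equation}
Apply this to both factors, take the $L^{r/2}$ average over $t'$, and use \eqref{e:BS}. We obtain
\begin{equation}\label{e:pair}
\Bigl\|\sup_{|t|\le N}|Tf_\tau\,Tf_{\tau'}|\Bigr\|_{L^{r/2}(|x|\le N)}\lesssim\theta^{d-\frac{2(d+1)}r}\bigl(\|f_\tau\|_2^2+\|f_{\tau'}\|_2^2\bigr).
\end{equation}

Let $\theta_0\sim N^{-1/2}$ be the smallest dyadic scale allowed in \eqref{e:BS}, and let $\tau$ have side $\theta_0$. By \eqref{e:timeconst} and H\"ormander's fixed-time $L^2$ bound for $T$, the function $\sup_{|t|\le N}|Tf_\tau|$ has $L^2(|x|\le N)$ norm
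\[
O\bigl((\theta_0N)^{1/2}\|f_\tau\|_2\bigr)=O\bigl(\theta_0^{-1/2}\|f_\tau\|_2\bigr).
\]
Its $L^\infty$ norm is $O(\theta_0^{d/2}\|f_\tau\|_2)$. By interpolation, \eqref{e:pair} also holds for equal or adjacent cubes of side $\theta_0$.

The Whitney decomposition expresses $(Tf)^2$ as the sum of $Tf_\tau\,Tf_{\tau'}$ over these two kinds of pairs. Each cube occurs in $O(1)$ pairs, so the triangle inequality gives
\[
\Bigl\|\sup_{|t|\le N}|Tf|\Bigr\|_{L^r(|x|\le N)}^2\lesssim\sum_{\text{dyadic }\theta\le1}\theta^{d-\frac{2(d+1)}r}\|f\|_2^2.
\]
The series converges because $r>\frac{2(d+3)}{d+1}>\frac{2(d+1)}d$. This completes the proof of Proposition~\ref{p:osc}.

\section{Zoll manifolds}

We now prove Theorem~\ref{t:zoll}. In this section $e(\theta)=e^{2\pi i\theta}$, and $K$ denotes a small power of the frequency.

If the geodesics have length $2\pi$, there is an integer $\alpha$ such that the spectrum of $-\Delta$ lies within a bounded distance of $\{(k+\alpha/4)^2:k\in\mathbf N\}$ \cite{CdV}. After rescaling the metric, we may therefore write $-\Delta=P_0^2+V$, where $P_0$ has integer spectrum and $V$ is a bounded operator commuting with $P_0$. Since
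\[
e^{it\Delta}=\sum_{j\ge0}\frac{(-it)^j}{j!}e^{-itP_0^2}V^j,
\]
a dyadic decomposition reduces the theorem to the following.

\begin{proposition}\label{p:zoll}
There exists $\delta_d>0$ with the following property. Let $M$ be compact and let $\lambda$ be a large integer. Suppose that $\|(\Delta+k^2)f_k\|_2\lesssim\|f_k\|_2$ for the integers $\lambda\le k<2\lambda$. Then for every measurable real function $\theta$ on $M$,
\[
\Bigl\|\sum_ke(-k^2\theta(x))f_k(x)\Bigr\|_{L^2(M)}^2\lesssim\lambda^{1-2\delta_d}\sum_k\|f_k\|_2^2.
\]
\end{proposition}

Put $n=(d+1)^2+1$ and $Z=K^{2d+6}$, where $K$ is the largest integer such that
\begin{equation}\label{e:K}
K^{d+1}Z^{2n+1}\le\lambda.
\end{equation}
We shall gain the factor $K^{-1/(2n)}$ over the trivial bound $\lambda$.

\subsection{Localization}

Cover $M$ by balls of radius $K/\lambda$ whose doubles have bounded overlap. On each ball use normal coordinates dilated by $\lambda$. Let $v_k$ be $f_k$ times a cutoff at scale $K$, equal to $1$ on $X=\{|x|\le K\}$ and supported in $2X$.

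Commuting the Laplacian with the cutoff produces coefficients of size $O(K^{-1})$. Replacing the metric by the Euclidean one produces coefficients of size $O(K^2\lambda^{-2})=O(K^{-1})$. Since $\|\nabla^jf_k\|_2\lesssim\lambda^j\|f_k\|_2$ for $j\le2$, it follows that
\[
\lambda^{-d}\sum_{\text{balls}}\Bigl(\|v_k\|_2^2+K^2\bigl\|(\Delta_{\R^d}+k^2/\lambda^2)v_k\bigr\|_2^2\Bigr)\lesssim\|f_k\|_2^2.
\]
Thus $v_k=b_k(D)h_k$, where
\[
b_k(\xi)=\bigl\langle K(|\xi|^2-k^2/\lambda^2)\bigr\rangle^{-1}\qquad\text{and}\qquad\lambda^{-d}\sum_{\text{balls}}\|h_k\|_2^2\lesssim\|f_k\|_2^2.
\]
Outside the annulus $\frac12\le|\xi|\le3$ we have $b_k=O(K^{-1})$, and Cauchy--Schwarz in $k$ gives an acceptable contribution. So from now on we multiply $b_k$ by the indicator of this annulus.

It remains to bound the operator $(h_k)\mapsto\sum_ke(-k^2\theta(x))b_k(D)h_k$ from $\ell^2L^2(\R^d)$ to $L^2(X)$. By the $TT^*$ method, it suffices to prove
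\begin{equation}\label{e:S}
\|S\|_{L^2(X)\to L^2(X)}\lesssim\lambda K^{-\frac1{2n}},\qquad S(x,y)=\sum_k\kappa_k(x-y)\,e\bigl(-k^2(\theta(x)-\theta(y))\bigr),
\end{equation}
where $\widehat{\kappa_k}=b_k^2$. For real $k\in[\lambda,2\lambda]$ we have
\begin{equation}\label{e:kappa}
|\kappa_k|\lesssim1,\qquad|\partial_k\kappa_k|\lesssim K/\lambda.
\end{equation}

\subsection{A continuous model}

For a measurable real function $\tau$ on $X$, let $S_\tau$ be the operator on $L^2(X)$ with kernel
\[
S_\tau(x,y)=\int_\lambda^{2\lambda}\kappa_k(x-y)\,e\bigl(-k^2(\tau(x)-\tau(y))\bigr)\,dk.
\]

\begin{lemma}\label{l:model}
Uniformly in $\tau$, we have $\|S_\tau\|\lesssim_\eps\lambda K^{-\frac1{d+1}+\eps}$.
\end{lemma}

\begin{proof}
In this proof $\Delta$ is the Euclidean Laplacian. If $H$ has Fourier support in the annulus above, then
\begin{equation}\label{e:global}
\Bigl\|\sup_{t\in\R}|e^{it\Delta}H|\Bigr\|_{L^2(X)}^2\lesssim K^{2s_d+\eps}\|H\|_2^2.
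\end{equation}
To see this, note that the frequency-localized propagator has a rapidly decaying kernel for $|t|\le K$ and $|x-y|\gg K$. So \eqref{e:osc2} with $E=0$, rescaled by a constant, gives
\[
\Bigl\|\sup_{|t-t'|\le K}|e^{it\Delta}H|\Bigr\|_{L^2(X)}^2\lesssim K^{2s_d+\eps}\bigl\|\jb{x/K}^{-1}e^{it'\Delta}H\bigr\|_2^2.
\]
Now integrate against $K^{-1}dt'$ and use the local smoothing estimate \cite{Sj,Ve}
\[
\int\bigl\|\jb{x/K}^{-1}e^{it'\Delta}H\bigr\|_2^2\,dt'\lesssim K\|H\|_2^2.
\]

We have $S_\tau=LL^*$, where $Lh=\int_\lambda^{2\lambda}e(-k^2\tau(x))b_k(D)h_k\,dk$. For each $\xi$, substitute $k^2/\lambda^2=|\xi|^2+\omega$, so that $dk\sim\lambda\,d\omega$. With $t(x)=2\pi\lambda^2\tau(x)$, this gives
\[
Lh(x)=\int e^{-it(x)\omega}\jb{K\omega}^{-1}\bigl(e^{it(x)\Delta}H_\omega\bigr)(x)\,d\omega.
\]
Here each $H_\omega$ has Fourier support in the annulus, and $\int\|H_\omega\|_2^2\,d\omega\lesssim\lambda\int\|h_k\|_2^2\,dk$. By \eqref{e:global} and Cauchy--Schwarz in $\omega$, we get $\|L\|^2\lesssim\lambda K^{2s_d-1+\eps}$.
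\end{proof}

\subsection{Major and minor arcs}

Let $\mathfrak M$ be the set of real numbers within $Z\lambda^{-2}$ of a fraction with denominator at most $Z$. Write $S=S^{\rm maj}+S^{\rm min}$, splitting the kernel according to whether $\theta(x)-\theta(y)\in\mathfrak M$. Both parts are self-adjoint.

By Dirichlet's theorem, each $\vartheta\notin\mathfrak M$ satisfies $|\vartheta-a/q|\le q^{-2}$ for some reduced fraction with $Z<q\le\lambda^2/Z$. Weyl's inequality \cite[Lemma 2.4]{Va} then bounds the sum of $e(-k^2\vartheta)$ over any subinterval of $[\lambda,2\lambda)$ by $O(\lambda^{1+\eps}Z^{-1/2})$. Summation by parts and \eqref{e:kappa} give
\begin{equation}\label{e:minor}
|S^{\rm min}(x,y)|\lesssim K\lambda^{1+\eps}Z^{-1/2}\lesssim\lambda K^{-d-1}.
\end{equation}
Since $|X|\sim K^d$, both $S^{\rm min}$ and its compression to any subset of $X$ have norm $O(\lambda/K)$.

For $x\in X$, let $X_x$ be the set of $y\in X$ such that $\theta(y)-\theta(x)$ is a sum of $n$ elements of $\mathfrak M$. Note that $0\in\mathfrak M$.

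\begin{lemma}\label{l:compress}
The compression of $S^{\rm maj}$ to $L^2(X_x)$ has norm $O(\lambda K^{-\frac1{d+1}+\eps})$.
\end{lemma}

\begin{proof}
By \eqref{e:minor} we may replace $S^{\rm maj}$ by $S$. On $X_x$ choose a measurable decomposition
\[
\theta(y)=\theta(x)+\rho(y)+\tau(y),
\]
where $\rho(y)$ is rational with denominator at most $Z^n$, and $|\tau(y)|\le nZ\lambda^{-2}$. For $y,y'\in X_x$, the denominator $q$ of $\rho(y)-\rho(y')$ is at most $Z^{2n}$. By \eqref{e:kappa}, the function
\[
k\mapsto\kappa_k(y-y')\,e\bigl(-k^2(\tau(y)-\tau(y'))\bigr)
\]
is bounded and has total variation $O(Z)$ on $[\lambda,2\lambda]$. Its sum over each residue class modulo $q$ is therefore $q^{-1}S_\tau(y,y')+O(Z)$. Put $J=(Z^n)!$, which is a multiple of $q$. Then
\[
S(y,y')=\frac1J\sum_{j=1}^Je(-j^2\rho(y))\,S_\tau(y,y')\,e(j^2\rho(y'))+O(Z^{2n+1}).
\]
The main term is an average of unitary conjugates of $S_\tau$, so Lemma~\ref{l:model} applies to it. By \eqref{e:K}, the error has operator norm $O(K^dZ^{2n+1})=O(\lambda/K)$.
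\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:zoll}]
Let $\phi_x=S^{\rm maj}(\cdot,x)$, so that $\|\phi_x\|_2^2\lesssim\lambda^2K^d$. For $0\le j\le n-1$, the function $(S^{\rm maj})^j\phi_x$ is supported in $X_x$. We bound the operator norm of $(S^{\rm maj})^n$ by its Hilbert--Schmidt norm and apply Lemma~\ref{l:compress}:
\[
\|S^{\rm maj}\|^{2n}\le\int_X\|(S^{\rm maj})^{n-1}\phi_x\|_2^2\,dx\lesssim K^{2d}\lambda^2\bigl(\lambda K^{-\frac1{d+1}+\eps}\bigr)^{2n-2}=\lambda^{2n}K^{-2+(2n-2)\eps}.
\]
For small $\eps$ this gives $\|S^{\rm maj}\|\lesssim\lambda K^{-1/(2n)}$, and \eqref{e:S} follows in view of \eqref{e:minor}. By \eqref{e:K}, $K$ is comparable to a positive power of $\lambda$ that depends only on $d$. This proves the proposition, and with it Theorem~\ref{t:zoll}.
\end{proof}

\end{document}
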